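\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ti}{T_{\rm in}}
\newcommand{\To}{T_{\rm out}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\avg}{avg}

\title{Local law and bulk universality for quantum graphs}
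\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quantum graphs with bounded degree, logarithmic girth, no backscattering and exponentially mixing classical dynamics. Ramanujan graphs with equi-transmitting vertex conditions are examples. From loop equations in the edge phases we obtain the following.
(i) A local law holds almost down to the scale of the level spacing.
(ii) The quartic overlaps of the eigenvectors take their Gaussian values.
(iii) For all rationally independent edge lengths in a fixed compact subset of $(0,\infty)$, the local statistics of the spectrum converge, as the graph grows, to those of the GOE, or of the GUE when time reversal symmetry is broken.

Statement (iii) is the Bohigas--Giannoni--Schmit conjecture for these graphs. The graph, the vertex conditions and the lengths are deterministic, and the only average is over the energy.
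\end{abstract}

\tableofcontents

\section{Introduction}

Quantum graphs are among the simplest quantum systems with a chaotic classical counterpart. Consider a finite simple graph and let $H$ be the set of its directed edges, with $N=|H|$. We write $v(h)$ for the head of $h\in H$ and $\bar h$ for the reversed edge. Each vertex $v$ carries a unitary matrix $\sigma_v$ indexed by $\{h:v(h)=v\}$, and each $h$ has a length $\ell_h>0$. Put $\sigma=\bigoplus_v\sigma_v$, $S_{hl}=\sigma_{\bar hl}$ and $\ell={\rm diag}(\ell_h)$. The spectrum $(k_j)$ is the increasing sequence of real solutions, with multiplicity, of
\begin{equation}\label{secular}
\det\big(1-e^{\ii k\ell}S\big)=0 .
\end{equation}
There are two symmetry classes. In the class $\beta=1$, $\sigma$ is symmetric and $\ell_h=\ell_{\bar h}$. If $\sigma$ is also real, the nonzero $k_j^2$ are the eigenvalues of a self-adjoint Laplacian on the metric graph \cite{BK}. In the class $\beta=2$, time reversal is broken by letting $\ell_h$ and $\ell_{\bar h}$ be unrelated.

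Bohigas, Giannoni and Schmit \cite{BGS} conjectured that classically chaotic systems have the local spectral statistics of random matrices. Kottos and Smilansky \cite{KS} observed this numerically for (\ref{secular}). Can it be proved for some explicit sequence of graphs? The difficulty is the lack of randomness. Averaging over the energy produces only one random phase per edge, and none of the usual comparisons with a Gaussian matrix is available.

This paper gives a positive answer for a class of expanders (Theorem \ref{th:main}). The starting point is the idea of Bourgade, Mody and Pain \cite{BMP} of combining loop equations into a closed inequality for high moments. We apply it to the edge phases.

\subsection{Bulk universality.}
We consider a sequence of graphs with $N\to\infty$. The classical dynamics is the doubly stochastic matrix $B_{hl}=|S_{hl}|^2$. We assume the following, with constants independent of $N$.
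\begin{enumerate}
\item[(A1)] The degrees are at most $d$ and the girth is at least $c\log N$.
\item[(A2)] There is no backscattering, $\sigma_{hh}=0$, and $|\sigma_{hl}|^2\le\theta<1$ for all $h,l$.
\item[(A3)] There is $\lambda<1$ such that $\|B^tf\|_2\le C\lambda^t\|f\|_2$ for all $t\ge0$ and all $f\in\R^H$ with zero sum.
\end{enumerate}
Let ${\rm Sine}_\beta$ be the bulk limit of the GOE ($\beta=1$) or of the GUE ($\beta=2$), normalized to have intensity $1/\pi$. With $\bar\ell=N^{-1}\sum_h\ell_h$, the spectrum seen from the energy $k$ is
\[
\Pi_{N,k}=\sum_j\delta_{N\bar\ell(k_j-k)/2}.
\]

\begin{theorem}\label{th:main}
Let $\beta\in\{1,2\}$ and assume (A1)--(A3). Suppose that the lengths lie in a fixed compact subset of $(0,\infty)$ and are rationally independent, where for $\beta=1$ we count one length per undirected edge. Then for any bounded function $F$ of a point configuration, continuous for the vague topology,
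\[
\lim_{N\to\infty}\lim_{E\to\infty}\frac1E\int_0^EF(\Pi_{N,k})\,{\rm d}k=\E F({\rm Sine}_\beta).
\]
\end{theorem}

\begin{corollary}\label{cor:gaps}
Under the same assumptions, let $k_1\le k_2\le\dots$ be the positive solutions of (\ref{secular}), and let $p_\beta$ be the Gaudin--Mehta law of the gaps of ${\rm Sine}_\beta$. For any continuous compactly supported $O$,
\[
\lim_{N\to\infty}\lim_{n\to\infty}\frac1n\sum_{j\le n}O\Big(\frac{N\bar\ell}2(k_{j+1}-k_j)\Big)=\int O\,{\rm d}p_\beta .
\]
\end{corollary}

\begin{remark}
Here is an explicit example. Fix a prime $p\equiv1\bmod4$ and take the non-bipartite $(p+1)$-regular Ramanujan graphs of \cite{LPS}, which satisfy (A1). Let $\sqrt p\,\sigma_v$ be the Paley conference matrix of order $p+1$. It is real and symmetric, with zero diagonal and entries $\pm1$ elsewhere, so (A2) holds with $\theta=1/p$. Then $B$ is the non-backtracking random walk, and (A3) follows from \cite[Proposition 3.1]{LP}. The Laplacians on these metric graphs therefore have GOE statistics.
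\end{remark}

\begin{remark}
We do not treat Kirchhoff conditions, which have backscattering, nor graphs with short cycles or a vanishing spectral gap. We obtain no rate of convergence.
\end{remark}

\subsection{Random phases and local law.}
By Weyl's equidistribution theorem, the energy average leads to the random unitary matrix
\[
U={\rm diag}(\omega_h)\,S .
\]
The $\omega_h$ are uniform on the unit circle and independent, except that $\omega_h=\omega_{\bar h}$ if $\beta=1$.

\begin{theorem}\label{th:phases}
Assume (A1)--(A3). The point process $\{x\in\R:\det(1-e^{2\ii x/N}U)=0\}$, counted with multiplicity, converges in distribution to ${\rm Sine}_\beta$.
\end{theorem}

The first step is a local law. Fix $c_1>0$ so small that $r=\lfloor c_1\log N\rfloor$ satisfies $d^r\le N^{1/10}$ and $10r$ is less than the girth.

\begin{theorem}\label{th:local}
Assume (A1)--(A3) and let $\e>0$ be small enough. For any $D>0$ and large $N$, with probability at least $1-N^{-D}$,
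\[
\sup_{0\le z\le1-N^{-1+\e}}\ \max_{a,b\in H}\Big|\Big((1-zU)^{-1}-\sum_{t<r}(zU)^t\Big)_{ab}\Big|\le CN^{-\e/3}.
\]
\end{theorem}

\subsection{Related works.}

\noindent{\it Quantum graphs.} The reduction to random phases is due to Barra and Gaspard \cite{BG}; see also \cite{BW}. Tanner \cite{Tan} conjectured that $U$ has random matrix statistics when $B$ has a large enough spectral gap. Periodic orbit expansions give the first terms of the form factor \cite{BSW}. Gnutzmann and Altland \cite{GA}, and then Pluha\v r and Weidenm\"uller \cite{PW}, derived universality by non-rigorous supersymmetric methods. Some hypothesis is needed, since Kirchhoff star graphs have different statistics \cite{BBK}. Vertex conditions without backscattering were introduced in \cite{HSW}, and Brammall and Winn \cite{BrW} proved quantum ergodicity for them on expanders with few short cycles. We know of no earlier proof of sine statistics for a deterministic sequence of graphs and vertex conditions.

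\medskip
\noindent{\it Sparse random matrices.} For adjacency matrices of random regular graphs, bulk universality was proved for growing degree in \cite{BHKY,BH} and recently for fixed degree \cite{OAI}; see also \cite{HHW}. In these works the graph itself is random, whereas ours is fixed.

\medskip
\noindent{\it Loop equations.} The recursive moment estimate of Lemma \ref{lem:rec} is the one used in \cite{BMP} for $\beta$-ensembles. It goes back to \cite{LS} and is close to Chatterjee's method \cite{Cha}. Bourgade and Huang \cite{BH} proved that the microscopic loop equations characterize ${\rm Sine}_\beta$. Their theorem, restated below as Theorem \ref{th:BH}, is the main external input of our proof.

Two other ideas are borrowed. The equation for squared resolvent entries is modeled on the one for band matrices in \cite{EKYY}. The use of positivity to pass from mesoscopic resolvents to single eigenvectors appears, for quadratic overlaps, in \cite{CES}.

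\subsection{Outline of the paper.}
Section \ref{sec:local} proves Theorem \ref{th:local} by two applications of the recursive moment estimate.

Section \ref{sec:comp} contains the main new step. At distance $L/N$ from the unit circle, with $L=N^\e$, we show that the moments of the resolvent agree with those of the circular ensemble up to any prescribed power of $1/L$. We then consider the tensor that measures how far the fourth moments of the eigenvectors are from Gaussian. Its weighted squared norm is a combination of such resolvent moments, and it is negligible for the circular ensemble. As this norm is a sum of nonnegative terms, each entry of the tensor is small. This gives microscopic information (Proposition \ref{prop:gauss}).

In Section \ref{sec:cons}, this information turns integration by parts in the phases into the loop equations of \cite{BH}, and the main results follow. Appendix \ref{app} collects two facts on circular ensembles.

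\medskip
\noindent{\bf Notation.} We set $L=N^\e$ and $\psi=L^{-1/3}$. The bound $X\lesssim Y$, or $X=O(Y)$, means $|X|\le(\log N)^CY$, where $C$ may depend on all fixed parameters. An event is \emph{overwhelming} if its probability is at least $1-N^{-D}$ for every $D$ and large $N$. The quantities we integrate are bounded by powers of $N$, so the complement of such an event is always negligible.

\section{Proof of the local law}\label{sec:local}

\subsection{Preliminaries.}
Write $l\to h$, and call $l$ a predecessor of $h$, if $v(l)=v(\bar h)$ and $l\neq\bar h$. By (A2), $U_{hl}=0$ unless $l\to h$. A path of length $t$ from $b$ to $a$ is a sequence $b=h_0\to\dots\to h_t=a$. By the girth condition, there is at most one path of length at most $4r$ from $b$ to $a$. Since $B$ is doubly stochastic, this gives
\begin{equation}\label{Bt}
|(U^t)_{ab}|^2=(B^t)_{ab}\quad(t\le r),\qquad (B^t)_{ab}\le\theta^{\min(t,r)}\quad(t\ge0).
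\end{equation}
By (A3) we can fix $\tau$ of order $\log N$, with $\tau\geq r$, such that $|(B^\tau)_{ab}-N^{-1}|\le N^{-10}$.

Let $z\in[0,1-L/N]$, $R=(1-zU)^{-1}$ and $R^0=\sum_{t<r}(zU)^t$. We will use the identity
\begin{equation}\label{ward}
(1-z^2)R^*R=R+R^*-1 .
\end{equation}
Call $(a,b)$ \emph{free} if there is no path of length $t<r$ from $b$ to $a$. In that case put $\mu_{ab}=0$, and otherwise put $\mu_{ab}=|(U^t)_{ab}|\le\theta^{t/2}$. The rows and columns of $\mu$ have Euclidean norm at most $\sqrt r$. If $l\ne l'$ have the same head, then $(l,\bar l)$, $(l',l)$ and $(l',\bar l)$ are free. Our control parameter is
\[
\Lambda=\max_{(a,b)\ {\rm free}}|R_{ab}| .
\]

\begin{lemma}\label{lem:det}
For all $a,b$ we have $|R_{ab}-R^0_{ab}|\le C\Lambda$. In particular $|R_{ab}|\le\mu_{ab}+C\Lambda$.
\end{lemma}
\begin{proof}
For free pairs this is the definition. Otherwise let $b=h_0\to\dots\to h_t=a$ be the short path, and use $R_{h_jb}=\delta_{h_jb}+z\sum_{l\to h_j}U_{h_jl}R_{lb}$. By uniqueness of short paths, $(l,b)$ is free for every predecessor $l$ of $h_j$ other than $h_{j-1}$. The errors $e_j=|(R-R^0)_{h_jb}|$ therefore satisfy $e_0\le d\Lambda$ and $e_j\le\sqrt\theta\,e_{j-1}+d\Lambda$.
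\end{proof}

\subsection{Combining loop equations.}
Let $D_l$ be $-\ii$ times the derivative along the simultaneous rotation of $\omega_l$ and $\omega_{\bar l}$. The loop equations are the identities $\E[D_lX]=0$ for Lipschitz $X$. We have
\begin{equation}\label{DR}
D_lR_{ab}=R_{al}(R-1)_{lb}+R_{a\bar l}(R-1)_{\bar lb}.
\end{equation}

\begin{lemma}\label{lem:rec}
Let $Z$ and $(Y_l)_{l\in H}$ be Lipschitz functions of the phases, and let $\alpha\ge0$ be a random variable. Suppose that almost surely
\[
\Big|Z-\sum_lD_lY_l\Big|\le\alpha,\qquad\sum_l|Y_l||D_lZ|\le\alpha^2 .
\]
Then $\E|Z|^{2q}\le(9q)^q\,\E\alpha^{2q}$ for every integer $q\ge1$.
\end{lemma}
\begin{proof}
Summing the loop equations for $Y_lZ^{q-1}\bar Z^q$ gives
\[
\E|Z|^{2q}\le\E[\alpha|Z|^{2q-1}]+(2q-1)\E[\alpha^2|Z|^{2q-2}].
\]
By H\"older's inequality, $x=\|Z\|_{2q}$ and $y=\|\alpha\|_{2q}$ satisfy $x^2\le xy+(2q-1)y^2$. Hence $x\le3\sqrt q\,y$.
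\end{proof}

To apply the lemma we need bounds on gradients. We write $X\in\cS(x)$ if, at almost every point of $\{\Lambda\le3\psi\}$, we have $X\lesssim x$ and there is a nonnegative vector $\nu$, depending on the point, such that
\[
\|\nu\|_2\le1,\qquad D_lX\lesssim x(\nu_l+\psi)\quad\text{for all }l .
\]
This class is stable under conjugation and convex combinations, and $\cS(x)\cS(y)\subset\cS(xy)$.

Take $\e$ so small that $\theta^{r/4}\le\psi$. We claim that
\begin{equation}\label{inS}
R_{ab}\in\cS(\psi)\quad\text{whenever }\mu_{ab}\le\psi .
\end{equation}
Indeed, by (\ref{DR}) and Lemma \ref{lem:det}, $|D_lR_{ab}|\le\sum_{k\in\{l,\bar l\}}(\mu_{ak}+C\psi)(\mu_{kb}+C\psi)$. The product $\mu_{ak}\mu_{kb}$ vanishes unless $k$ lies on the unique path of length less than $2r$ from $b$ to $a$. For these at most $2r$ values of $k$ it is at most $\max(\mu_{ab},\theta^{r/2})\le\psi$. This proves (\ref{inS}).

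It follows that $\Lambda\in\cS(\psi)$. For $j=1,2$, let $\chi_j$ be the piecewise linear function of $\Lambda$ equal to $1$ for $\Lambda\le j\psi$ and to $0$ for $\Lambda\ge(j+1)\psi$. Then $\chi_j\in\cS(1)$.

\subsection{Proof of Theorem \ref{th:local}.}
Fix $z$ and a free pair $(a,b)$. Let $r_0$ be the largest integer with $d^{r_0}\le\psi^{-1/4}$. Then $\theta^{r_0}\lesssim\psi^\kappa$ for some $\kappa=\kappa(d,\theta)\in(0,1/4]$, and $r_0\le r/2$ for small $\e$. Set
\[
T=\sum_h(B^{r_0})_{ah}|R_{hb}|^2 .
\]

\emph{First step: $T\lesssim\psi^{2+\kappa/5}$ on $\{\Lambda\le2\psi\}$, with overwhelming probability.}
We work on $\{\Lambda\le3\psi\}$. For $h\ne b$ we have
\begin{equation}\label{Teq}
|R_{hb}|^2=z^2\sum_lB_{hl}|R_{lb}|^2+z^2X_h,\qquad X_h=\sum_{l\ne l'}S_{hl}\bar S_{hl'}R_{lb}\bar R_{l'b}.
\end{equation}
Call $h$ bad if $h=b$ or if $\mu_{lb}>\psi$ for some predecessor $l$ of $h$. A bad $h$ is reached from $b$ by a path of length at most $C\log(1/\psi)$, so there are at most $\psi^{-C}$ of them, with $C=C(d,\theta)$. As $(a,b)$ is free, $(B^t)_{ah}\ne0$ then forces $t\ge r/2$. By (\ref{Bt}), $\sum_{t<\tau}\sum_{h\ \rm bad}(B^t)_{ah}\le\tau\psi^{-C}\theta^{r/2}\le\psi^3$ for small $\e$.

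We iterate (\ref{Teq}) from time $r_0$ to time $\tau$. By (\ref{ward}), the term at time $\tau$ is at most $2N^{-1}\sum_h|R_{hb}|^2\lesssim1/L=\psi^3$. Thus
\[
T=\sum_{h\ \rm not\ bad}w_hX_h+O(\psi^3),\qquad w_h=\sum_{t=r_0}^{\tau-1}z^{2(t-r_0+1)}(B^t)_{ah}.
\]
By (\ref{Bt}), $\|w\|_1\lesssim1$ and $\|w\|_2\lesssim\psi^{\kappa/2}$. The same bounds hold for $m_l=\sum_{h:\,l\to h}w_h$. We apply Lemma \ref{lem:rec} to
\[
Z=\chi_2\sum_{h\ \rm not\ bad}w_hX_h,\qquad Y_l=\chi_2\sum_{h\ \rm not\ bad}w_h\sum_{l'\ne l}S_{hl}\bar S_{hl'}R_{lb}\bar R_{l'b}.
\]
By (\ref{inS}), $Z\in\cS(\psi^2)$ and $Y_l\lesssim m_l\psi^2$. For the pairs $l\neq l'$ appearing here, $R_{ll}-1$, $R_{l\bar l}$, $R_{l'l}$ and $R_{l'\bar l}$ are $O(\psi)$. So (\ref{DR}) gives
\[
D_l(R_{lb}\bar R_{l'b})=R_{lb}\bar R_{l'b}+O\big(\psi^2(\mu_{\bar lb}+\psi)\big).
\]
Using $\chi_2\in\cS(1)$ and the Cauchy--Schwarz inequality, we obtain
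\[
Z-\sum_lD_lY_l\lesssim\psi^2(\|m\|_2+\psi\|m\|_1)\lesssim\psi^{2+\kappa/2},\qquad\sum_l|Y_l||D_lZ|\lesssim\psi^{4+\kappa/2}.
\]
The lemma applies with a deterministic $\alpha\lesssim\psi^{2+\kappa/4}$. Markov's inequality with large $q$ concludes this step.

\emph{Second step: $|R_{ab}|\le\psi/2$ on $\{\Lambda\le\psi\}$, with overwhelming probability.}
Since $(a,b)$ is free, $R_{ab}=\sum_lc_lR_{lb}$ with $c_l=z^{r_0}(U^{r_0})_{al}$. These coefficients satisfy
\[
D_lc_l=0,\qquad\max_l|c_l|\lesssim\psi^{\kappa/2},\qquad\sum_l|c_l|\le\psi^{-1/8},\qquad\sum_l|c_l|^2|R_{lb}|^2\le T .
\]
If $c_l\ne0$ then $\mu_{lb}\le\theta^{r/4}\le\psi$. For such $l$, (\ref{DR}) gives
\[
D_lR_{lb}=R_{lb}+R_{l\bar l}(R^0-1)_{\bar lb}+O(\psi^2),\qquad D_lR_{l\bar l}=R_{l\bar l}+O(\psi^2).
\]
Moreover $D_l(R^0-1)_{\bar lb}=(R^0-1)_{\bar lb}$, because the short path from $b$ to $\bar l$ collects the phase of this edge exactly once. Therefore $\hat R_l=R_{lb}-\frac12R_{l\bar l}(R^0-1)_{\bar lb}$ satisfies
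\[
D_l\hat R_l=R_{lb}+O(\psi^2),\qquad\hat R_l-R_{lb}\lesssim\psi\mu_{\bar lb}.
\]
For any nonnegative $\nu$ with $\|\nu\|_2\le1$ we then have
\[
\sum_l|c_l||\hat R_l|(\nu_l+\psi)\lesssim T^{1/2}+\psi^{1+\kappa/2}+\psi^{15/8}=:\xi .
\]
Take $Z=\chi_1R_{ab}\in\cS(\psi)$ and $Y_l=\chi_1c_l\hat R_l$. Then $Z-\sum_lD_lY_l\lesssim\xi$ and $\sum_l|Y_l||D_lZ|\lesssim\psi\xi$, and both vanish when $\Lambda>2\psi$. By the first step, Lemma \ref{lem:rec} applies with $\alpha\lesssim\psi^{1+\kappa/20}$ on an overwhelming event. The claim follows from Markov's inequality.

\emph{Third step: continuity.}
With overwhelming probability, $\Lambda\le\psi$ implies $\Lambda\le\psi/2$ at all points of a grid of mesh $N^{-3}$ in $[0,1-L/N]$. The function $\Lambda$ is $N^2$-Lipschitz in $z$ and vanishes at $z=0$. Hence $\Lambda\le\psi$ on the whole interval, and Lemma \ref{lem:det} concludes the proof.\qed

\section{Comparison with the circular ensembles}\label{sec:comp}

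In this section $z=1-L/N$.

\subsection{Cavities.}
Write $U=J\sigma$, where $J_{h\bar h}=\omega_h$ and the other entries of $J$ vanish. Let $V$ be a set of vertices. Its \emph{ports} are the elements of $\partial V=\{h:v(h)\in V,\ v(\bar h)\notin V\}$. Let $1_{V^c}$ be the projection on the coordinates $h$ with $v(h)\notin V$, and define
\[
\Gamma^V=(1-zJ\sigma1_{V^c})^{-1}zJ,\qquad\Theta^V=(\Gamma^V_{hb})_{h,b\in\partial V}.
\]
Thus $\Gamma^V_{hb}$ is the amplitude arriving along $h$ when a unit wave is sent along $\bar b$ and every wave reaching $V$ is absorbed.

The matrix $\Theta^V$ is symmetric if $\beta=1$, and it does not depend on the phases of the edges inside $V$. The phases of the port edges enter $\Theta^V_{hb}$ only through the factor $\omega_h\omega_{\bar b}$. For $b\in\partial V$, the column $x=\Gamma^Ve_b$ solves $x=zJ(e_b+\sigma1_{V^c}x)$. Taking scalar products gives
\begin{equation}\label{ward2}
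\sum_{h}\Gamma^V_{hb}\bar\Gamma^V_{hb'}=\frac{z^2}{1-z^2}\big(1-(\Theta^V)^*\Theta^V\big)_{b'b},\qquad b,b'\in\partial V .
\end{equation}
In particular $\|\Theta^V\|\le z$.

We call $V$ \emph{$\varrho$-good} if every non-backtracking walk that leaves $V$ and comes back to it has more than $\varrho$ edges. Let $c_0=\log(1/\theta)/(8\log d)$, which is at most $1/8$, and $\varrho_k=c_0^kr$. Let $\cV_k$ be the family of $\varrho_k$-good sets with at most $8+kr$ vertices. Note that $\cV_k\subset\cV_{k+1}$.

\begin{lemma}\label{lem:cavity}
Fix $k$ and let $\e$ be small enough. With overwhelming probability, $\|\Theta^V\|\lesssim\psi$ and $\Gamma^V_{hb}\lesssim1$ for all $V\in\cV_k$, $h\in H$ and $b\in\partial V$.
\end{lemma}
\begin{proof}
Let $\Gamma=\Gamma^\emptyset=zRJ$, so that $|\Gamma_{hb}|=z|R_{h\bar b}|$. By Theorem \ref{th:local} these entries are bounded. If $h,b\in\partial V$, goodness gives $\mu_{h\bar b}\le\theta^{(\varrho_k-1)/2}\le\psi$. Hence the block $\Gamma_{\partial\partial}$ has norm $O(\psi)$.

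If $h$ is an edge inside $V$ then $\Gamma^V_{hb}=0$. For any other $h$, the resolvent identity gives $\Gamma_{h\partial}=\Gamma^V_{h\partial}(1+M_V\Gamma_{\partial\partial})$. Here $M_V$ maps the waves entering $V$ to the waves leaving it after scattering inside, so $\|M_V\|\le1$. Inverting $1+M_V\Gamma_{\partial\partial}$ proves both bounds.
\end{proof}

The reference model is an $N\times N$ matrix $\wt U$ from the COE if $\beta=1$ and from the CUE if $\beta=2$. With $1_{>m}$ the projection on the last $N-m$ coordinates, let
\[
\wt\Gamma_m=(1-z\wt U1_{>m})^{-1}z\wt U,
\]
and let $\wt\Theta_m$ be its upper left $m\times m$ block. They satisfy (\ref{ward2}), and $\|\wt\Theta_m\|\lesssim\psi$ with overwhelming probability if $m\lesssim1$ (Lemma \ref{lem:A1}).

A \emph{junction} is a unitary matrix on $\C^m\oplus\C^{m'}$, symmetric if $\beta=1$, of the form
\[
\begin{pmatrix}0&\To\\ \Ti&M\end{pmatrix}.
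\]
To a junction and an $m'\times m'$ matrix $\Theta$ we associate
\begin{equation}\label{Xi}
\Xi(\Theta)=\Theta(1-M\Theta)^{-1}\Ti .
\end{equation}
Lemma \ref{lem:A2} shows that the reference model is stable under this operation.

\subsection{Moments of the cavity matrix.}
Let $F$ be a polynomial in the entries of a $\partial V\times\partial V$ matrix and their conjugates. Identify $\partial V$ with $\{1,\dots,m\}$ and set
\[
\Delta(F)=\E F(\Theta^V)-\E F(\wt\Theta_m).
\]

\begin{proposition}\label{prop:comp}
Fix $K\ge1$ and let $\e$ be small enough, depending on $K$. Then $\Delta(F)\lesssim L^{-K/12}$ for all $V\in\cV_0$ and all monomials $F$ of degree at most $K$.
\end{proposition}

\begin{proof}
We consider $V\in\cV_k$ for $k\le K(2K+1)$. Errors of size $N^{-c}$, with $c>0$ independent of $\e$, are called negligible. We choose $\e$ so that they are at most $L^{-K}$.

The \emph{legs} of a monomial are the row indices of its factors if $\beta=2$, and both their row and column indices if $\beta=1$. Let $u(F)\le2K$ be the number of ports carrying a leg. Suppose that at some port the factors $\Theta$ and the factors $\bar\Theta$ have different numbers of legs. Rotating the phase of this port shows that both expectations in $\Delta(F)$ vanish. We may therefore assume that $F$ has degree $n\in[2,K]$ and is of the form
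\[
F=\Theta_{h_0b}\bar\Theta_{h_0b'}F_0 .
\]

\emph{First step: moving a pair of legs through the graph.}
For $h\in H$ let
\[
f(h)=\E\big[\Gamma^V_{hb}\bar\Gamma^V_{hb'}F_0(\Theta^V)\big],\qquad x(h)=\sum_{l\ne l'}S_{hl}\bar S_{hl'}\,\E\big[\Gamma^V_{lb}\bar\Gamma^V_{l'b'}F_0(\Theta^V)\big].
\]
Lemma \ref{lem:cavity} gives $f\lesssim1$. If $v(\bar h)\notin V$, then as in (\ref{Teq}) we have $f(h)=z^2(Bf)(h)+z^2x(h)$. Replacing $z^2$ by $1$ here makes a negligible error.

Let $t_0=\lfloor\varrho_k/4\rfloor$. Call $(t,h)$ \emph{near} if $t<t_0$ and $(B^t)_{h_0h}\ne0$. Call it \emph{far} if $t_0\le t<\tau$ and $v(\bar h)$ is at distance more than $\varrho_{k+1}$ from $V$. By (\ref{Bt}), the other pairs with $t<\tau$ have total weight $\sum(B^t)_{h_0h}\lesssim d^{\varrho_{k+1}}\theta^{t_0}\lesssim\theta^{\varrho_k/8}$, which is negligible. We write $f=B^\tau f+\sum_{t<\tau}B^t(f-Bf)$ and evaluate $B^\tau f$ with (\ref{ward2}). Up to a negligible error,
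\begin{equation}\label{graphrec}
\E F(\Theta^V)=\frac{z^2}{N(1-z^2)}\E F_1(\Theta^V)+\sum_{(t,h)\ \rm near\ or\ far}(B^t)_{h_0h}\,x(h),
\end{equation}
where $F_1=(1-\Theta^*\Theta)_{b'b}F_0$.

\emph{Second step: enlarging the cavity.}
If $(t,h)$ is near, let $V'$ be the union of $V$ and the tails of the edges of the path from $h$ to $h_0$. This attaches a path of at most $\varrho_k/4$ vertices to $V$ at the port $h_0$. If $(t,h)$ is far, let $V'=V\cup\{v(\bar h)\}$. In both cases $V'\in\cV_{k+1}$, and the predecessors of $h$ are ports of $V'$ but not of $V$.

The added vertices form a tree without backscattering, so a wave that enters it from $V$ cannot return to $V$ inside the tree. Let $y$ be the waves emitted at $\partial V$ and $x$ the waves arriving at $\partial V'$. The waves leaving through $\partial V'$ are then $\Ti y+Mx$, and those arriving at $\partial V$ are $\To x$. The matrices $\Ti$ and $\To$ act as the identity on the ports common to $V$ and $V'$. All three matrices depend only on phases inside $V'$, so they are independent of $\Theta^{V'}$. Solving $x=\Theta^{V'}(\Ti y+Mx)$ gives, with the notation (\ref{Xi}),
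\[
\Gamma^V_{lb}=\Xi(\Theta^{V'})_{lb}\quad(l\in\partial V'),\qquad\Theta^V=\To\,\Xi(\Theta^{V'}).
\]
Setting $z=1$ inside the tree changes the three matrices by $O(L/N)$. The tree is then lossless, and reciprocal if $\beta=1$, so they form a junction. Up to a negligible error, $x(h)=\E\Phi(\Theta^{V'})$, where
\[
\Phi=\sum_{l\ne l'}S_{hl}\bar S_{hl'}\,\Xi_{lb}\bar\Xi_{l'b'}F_0(\To\Xi).
\]
Let $\wt x(t,h)=\E\Phi(\wt\Theta_{m'})$, with $m'=|\partial V'|$.

\emph{Third step: the reference model satisfies the same relation.}
Consider the $N\times N$ matrix $Q=\E[\wt\Gamma_me_b(\wt\Gamma_me_{b'})^*F_0(\wt\Theta_m)]$. It commutes with the real rotations of the last $N-m$ coordinates, so $Q=Q_\partial\oplus q_0\,{\rm Id}$ for a scalar $q_0$. We have $Q_{h_0h_0}=\E F(\wt\Theta_m)$. Taking the trace and using (\ref{ward2}) shows that, up to a negligible error,
\[
q_0=\frac{z^2}{N(1-z^2)}\E F_1(\wt\Theta_m).
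\]
By Lemma \ref{lem:A2}, conditionally on the junction,
\[
\E\big[\Xi_{lb}\bar\Xi_{l'b'}F_0(\To\Xi)\big]=q_0\delta_{ll'}+\big(\To^*(Q_\partial-q_0)\To\big)_{ll'}.
\]
Let $l$ be a predecessor of $h$. In the far case the column $l$ of $\To$ vanishes, so $\wt x(t,h)=0$. In the near case its only nonzero entry is $(\To)_{h_0l}=(U^t)_{h_0h}\,\omega_hS_{hl}$. Therefore
\[
\wt x(t,h)=(Q_{h_0h_0}-q_0)\,(B^t)_{h_0h}\Big(1-\sum_lB_{hl}^2\Big).
\]
Put $\pi_t=\sum_h(B^t)_{h_0h}^2$, so that $\pi_0=1$ and $\pi_t\le\theta^t$ for $t\le r$. By uniqueness of short paths,
\[
\sum_{(t,h)}(B^t)_{h_0h}\,\wt x(t,h)=(Q_{h_0h_0}-q_0)\sum_{t<t_0}(\pi_t-\pi_{t+1})=(Q_{h_0h_0}-q_0)(1-\pi_{t_0}).
\]
So (\ref{graphrec}) also holds for the reference model, with $\wt x$ in place of $x$. Subtracting the two relations, we obtain
\begin{equation}\label{diff}
\Delta(F)\lesssim L^{-1}|\Delta(F_1)|+\max|\Delta(\Phi)|+L^{-K}.
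\end{equation}
The maximum is over the near and far pairs and over the phases of the junction.

\emph{Fourth step: induction.}
Expand $(1-M\Theta)^{-1}$ in $\Phi$ as a geometric series. By Lemmas \ref{lem:cavity} and \ref{lem:A1}, the terms of degree larger than $K$ contribute $O(\psi^{K+1})$ to both expectations. What remains is a combination of $O(1)$ monomials of degrees between $n$ and $K$, with coefficients $O(1)$.

The monomials of degree $n$ come from replacing $\Xi$ by $\Theta\Ti$. They keep every leg of $F$ that is not at $h_0$, and they have legs at two new ports $l\ne l'$. So they have legs on at least $u(F)+1$ ports.

Let $\delta_k(u)$ be the maximum of $L^{n/4}|\Delta(F)|$ over $V\in\cV_k$ and over monomials $F$ of degree $n\le K$ with $u(F)\ge u$. Let $\delta_k=\delta_k(0)$, and set $\delta_k(2K+1)=0$. The polynomial $F_1$ is a sum of $O(1)$ monomials of degree $n-2$ or $n$. Since $L^{K/4}\psi^{K+1}\le L^{-K/12}$, (\ref{diff}) gives
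\[
\delta_k(u)\lesssim\delta_{k+1}(u+1)+L^{-1/4}\delta_{k+1}+L^{-K/12}.
\]
Iterating $2K+1$ times yields $\delta_k\lesssim L^{-1/4}\delta_{k+2K+1}+L^{-K/12}$. We apply this last bound $K$ times. We conclude with the a priori estimate $\delta_k\lesssim1$, which follows from $\|\Theta\|\lesssim\psi$.
\end{proof}

\subsection{Gaussian overlaps.}
The matrix $J$ has one $2\times2$ block for each undirected edge $e$. Let $P_e$ be the projection on this block, and let $\avg_e$ be the average over the $N/2$ edges. Choose a block diagonal unitary square root $J^{1/2}$, symmetric if $\beta=1$, and put
\[
W=J^{1/2}\sigma J^{1/2},\qquad A=(1-zW)^{-1}+(1-zW^*)^{-1}-1=\frac{1-z^2}{|1-zW|^2}.
\]
Then $W=J^{-1/2}UJ^{1/2}$. If $\beta=1$, $W$ is symmetric, so its eigenvectors can be taken real and $A$ is real.

Let $g_1,g_2$ be independent standard Gaussian vectors, real if $\beta=1$ and complex if $\beta=2$. The matrix $\mathsf P=N^{-1}(g_1g_1^*+g_2g_2^*)$ is the Gaussian model for $P_e$. We write $\E_g$ for the expectation over $g_1,g_2$, and note that $\E_g\mathsf P=\avg_eP_e=2/N$. Define
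\[
\cN=\Big\|(A^{1/2})^{\otimes2}\Big(\avg_eP_e\otimes P_e-\E_g\,\mathsf P\otimes\mathsf P\Big)(A^{1/2})^{\otimes2}\Big\|_{\HS}.
\]
In the eigenbasis of $W$, $\cN^2$ is a weighted sum of the squared deviations of all quartic overlaps from their Gaussian values.

\begin{proposition}\label{prop:gauss}
Fix $K\ge1$ and let $\e$ be small enough, depending on $K$. Then $\E\,\cN^2\lesssim L^{-K/12}$.
\end{proposition}

\begin{proof}
Wick's formula gives, for matrices $X,Y$ that are symmetric if $\beta=1$,
\begin{equation}\label{wick}
\begin{aligned}
\tfrac{N^2}4\E_g\Tr(\mathsf PX\mathsf PY)&=\tfrac12\Tr X\Tr Y+\big(\tfrac12+\tfrac1\beta\big)\Tr XY,\\
\tfrac{N^2}4\E_g\Tr(\mathsf PX)\Tr(\mathsf PY)&=\Tr X\Tr Y+\tfrac1\beta\Tr XY .
\end{aligned}
\end{equation}
With $\mathsf P'$ an independent copy of $\mathsf P$,
\[
\cN^2=\avg_{e,e'}(\Tr P_eAP_{e'}A)^2-2\avg_e\E_g(\Tr P_eA\mathsf PA)^2+\E_g(\Tr\mathsf PA\mathsf P'A)^2 .
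\]
We evaluate the Gaussian expectations by (\ref{wick}), and we insert $1=\frac N2\avg_eP_e$ between adjacent factors $A$. This gives $\cN^2=\avg_{e_1,\dots,e_4}\mathcal P$, where, writing $P_i=P_{e_i}$ and $a_{ij}=\Tr P_iAP_jA$,
\[
\mathcal P=a_{12}^2-2a_{12}a_{13}-\tfrac2\beta\Tr(P_1AP_2AP_1AP_3A)+\gamma_1a_{12}a_{34}+\gamma_2\Tr(P_1AP_2AP_3AP_4A).
\]
The constants $\gamma_1,\gamma_2$ depend only on $\beta$. Thus $\mathcal P$ is a fixed polynomial in the $8\times8$ submatrix of $A$ indexed by the four edges. By construction, its average vanishes for every $A$ when $P_1,\dots,P_4$ are replaced by independent copies of $\mathsf P$.

For all but a fraction $N^{-1/2}$ of the quadruples, the four edges are at mutual distance more than $r$. The other quadruples contribute $O(N^{-1/2})$, by Theorem \ref{th:local}. For a separated quadruple, the set $V$ of the eight endpoints belongs to $\cV_0$. Split the directed edges with head in $V$ into the eight inner ones and the ports. Since $\sigma_{hh}=0$, the matrix
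\[
(J^{1/2}\oplus1)\Big(\bigoplus_{v\in V}\sigma_v\Big)(J^{1/2}\oplus1)
\]
is a junction with $m=8$, independent of $\Theta^V$. By the Schur complement formula, the $8\times8$ block of $(1-zW)^{-1}$ equals $(1-z\To\Xi(\Theta^V))^{-1}$.

We expand $\mathcal P$ in $\Theta^V$ up to degree $K$ and apply Proposition \ref{prop:comp}. This replaces $\Theta^V$ by the reference matrix, with an error $O(L^{-K/12})$. By Lemma \ref{lem:A2}, the block then has the law of $(1-z\wt\Theta_8)^{-1}$. Up to $O(L/N)$ this is $(1-\wt\Theta_8)^{-1}$, the upper left block of $(1-z\wt U)^{-1}$. Hence
\[
\E\,\cN^2=\E\,\mathcal P(\wt A_8)+O(L^{-K/12}),
\]
where $\wt A$ is defined from $\wt U$ in the same way as $A$ from $W$, and $\wt A_8$ is its upper left block.

Finally, let $\mathsf g$ be an independent $N\times8$ standard Gaussian matrix, and $\mathsf m=(\mathsf g^*\mathsf g/N)^{1/2}$. By the invariance of $\wt U$ under conjugation, $\mathsf g^*\wt A\mathsf g/N$ has the law of $\mathsf m\wt A_8\mathsf m$. We have $\E\,\mathcal P(\mathsf g^*\wt A\mathsf g/N)=0$ by construction. With overwhelming probability, $\mathsf m=1+O(N^{-1/2})$ and $\|\wt A_8\|\lesssim1$. So $\E\,\mathcal P(\wt A_8)\lesssim N^{-1/2}$.
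\end{proof}

\section{Consequences of the comparison}\label{sec:cons}

\subsection{Microscopic loop equations.}
We use the following criterion. It is \cite[Theorem 1.9]{BH}, with the event $\Omega_N$ there taken to be the whole space. A Nevanlinna function is called particle-generated if the measure in its integral representation is a locally finite sum of unit masses. It is extended to the lower half-plane by reflection.

\begin{theorem}[Bourgade and Huang]\label{th:BH}
Let $\beta>0$ be rational. Let $s=s_N$ be random particle-generated Nevanlinna functions, each with finite moments of all orders. Write $s_j=s(w_j)$, $\Phi=\prod_{j=2}^ps_j$ and $\Phi_j=\prod_{i\ne1,j}s_i$. Suppose that for every $p\ge1$, uniformly for $w_1,\dots,w_p$ in compact subsets of $\C\setminus\R$,
\begin{equation}\label{BH}
\E\Big[\Big(s_1^2+1+\Big(\frac2\beta-1\Big)s_1'\Big)\Phi+\frac2\beta\sum_{j=2}^p\partial_{w_j}\frac{s_1-s_j}{w_1-w_j}\,\Phi_j\Big]={\rm o}(1)\Big(1+\E\max_j|s_j|^{p+1}\Big).
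\end{equation}
Then the poles of $s_N$ converge in distribution to ${\rm Sine}_\beta$, for the vague topology.
\end{theorem}

From now on $R(\zeta)=(1-\zeta W)^{-1}$. For $w\in\C\setminus\R$ and $\zeta=e^{2\ii w/N}$, put
\[
G(w)=\frac\ii N\big(2R(\zeta)-1\big),\qquad s(w)=\Tr G(w).
\]
An eigenvalue $e^{-2\ii x/N}$ of $W$ gives the eigenvalue $N^{-1}\cot((x-w)/N)$ of $G(w)$. So $s$ is particle-generated, and its poles form the point process of Theorem \ref{th:phases}.

Fix a compact set of values of $w$ and a point $w_1$ in it, and let $\rho=1+|s(w_1)|$. By the Schwarz--Pick lemma, $s(w)$ and $s'(w)$ are $O(\rho)$ on this set. The same lemma gives $\rho\lesssim L$ on the event of Theorem \ref{th:local}, because $s=\ii+O(\psi)$ at the point where $\zeta=z$. The analogue of (\ref{ward}) gives $\|R(\zeta)\|_\HS^2\lesssim N^2\rho$.

Define the bilinear forms
\[
\cQ_1(X,Y)=\tfrac{N^2}4\avg_e\Tr(P_eXP_eY),\qquad\cQ_2(X,Y)=\tfrac{N^2}4\avg_e\Tr(P_eX)\Tr(P_eY),
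\]
and let $\cQ_1^g,\cQ_2^g$ be the right-hand sides of (\ref{wick}).

\begin{lemma}\label{lem:Q}
On the event of Theorem \ref{th:local}, for $i=1,2$ and $w,w'$ in the compact set,
\[
(\cQ_i-\cQ_i^g)\big(G(w),G(w')\big)\lesssim(\psi+L^2\cN)\rho .
\]
\end{lemma}
\begin{proof}
A partial fraction decomposition gives
\[
R(\zeta)=\alpha_1AR(\zeta)+R(z)+\alpha_2A,\qquad\alpha_1=\frac{(1-z\zeta)(1-z/\zeta)}{1-z^2}\lesssim\frac LN,\qquad\alpha_2=\frac{z/\zeta-1}{1-z^2}\lesssim1 .
\]
Accordingly $G(w)=G^\flat+G^\sharp$, where
\[
G^\flat=A^{1/2}\mathsf KA^{1/2},\qquad\mathsf K=\frac{2\ii\alpha_1}NR(\zeta),\qquad G^\sharp=\frac\ii N\big(2R(z)+2\alpha_2A-1\big).
\]
We have $\|\mathsf K\|_\HS\lesssim L\rho^{1/2}/N$. Theorem \ref{th:local} and (\ref{ward}) give, with $\gamma=\ii(1+2\alpha_2)$ and uniformly in $e$,
\begin{equation}\label{sharp}
NP_eG^\sharp P_e=\gamma P_e+O(\psi),\qquad\Tr G^\sharp=\gamma+O(\psi),\qquad\|G^\sharp\|_\HS^2\lesssim L^{-1}.
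\end{equation}
In particular $\Tr G^\flat\lesssim\rho$ and $\|G^\flat\|^2_\HS\lesssim\rho$.

Suppose first that both arguments are of type $\flat$. Then $\cQ_i-\cQ_i^g$ is $N^2/4$ times the pairing of the tensor defining $\cN$ with $\mathsf K\otimes\mathsf K'$, composed with the flip of the two factors when $i=1$. By the Cauchy--Schwarz inequality it is $O(L^2\cN\rho)$.

The same bound applies to the pair $(G^\flat,(G^\flat)^*)$, and yields
\[
\avg_e\|NP_eG^\flat P_e\|_\HS^2=4\cQ_1\big(G^\flat,(G^\flat)^*\big)\lesssim\rho^2+L^2\cN\rho .
\]
Now let the first argument be $G^\sharp$, and let the second one, $Y$, be of either type. By (\ref{sharp}) and the last display, $\cQ_1$ and $\cQ_1^g$ both equal $\frac\gamma2\Tr Y$, and $\cQ_2$ and $\cQ_2^g$ both equal $\gamma\Tr Y$, up to $O(\psi\rho(1+L^2\cN))$. The forms are symmetric, so this covers all cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:phases}]
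Let $\partial_e$ be the derivative along the rotation of both phases of $e$. With the local choice of square root for which $\partial_eW=\frac\ii2(P_eW+WP_e)$, we have
\[
\partial_eG=\frac N2GP_eG+\frac{P_e}{2N},\qquad G'=G^2+N^{-2}.
\]
The function $Y_e(w)=\frac N2\Tr P_eG(w)$ does not depend on the choice of square root. It satisfies
\[
\avg_eY_e=s,\qquad\partial_es=Y_e',\qquad\partial_eY_e=\tfrac{N^2}4\Tr(P_eGP_eG)+\tfrac12 .
\]
Write $G_j=G(w_j)$. Averaging the loop equations $\E[\partial_e(Y_e(w_1)\Phi)]=0$ over $e$ gives
\begin{equation}\label{exact}
\E\Big[\Big(\cQ_1(G_1,G_1)+\tfrac12\Big)\Phi+\sum_{j=2}^p\partial_{w_j}\cQ_2(G_1,G_j)\,\Phi_j\Big]=0 .
\end{equation}
We replace $\cQ_i$ by $\cQ_i^g$, using Lemma \ref{lem:Q} and Cauchy's formula for the derivative. Since $\rho\lesssim L$ with overwhelming probability, the error is
\[
O\big(\psi\,\E\rho^p+L^{p+2}\,\E\,\cN+N^{-1}\big).
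\]
Given $p$, we take $K=24(p+3)$ and then $\e$ as in Proposition \ref{prop:gauss}. This error is then ${\rm o}(1)\E\rho^p$. Note that $\e$ may depend on $p$, because it does not appear in (\ref{BH}).

The addition formula for the cotangent gives
\[
\Tr G_1^2=s_1'-N^{-1},\qquad\Tr G_1G_j=\frac{s_1-s_j}{w_1-w_j}+O(\rho/N).
\]
Multiplying (\ref{exact}) by $2$, we find
\[
\E\Big[\Big(s_1^2+1+\Big(1+\frac2\beta\Big)s_1'\Big)\Phi+\sum_{j=2}^p\Big(2s_1s_j'+\frac2\beta\partial_{w_j}\frac{s_1-s_j}{w_1-w_j}\Big)\Phi_j\Big]={\rm o}(1)\E\rho^p .
\]
On the other hand, averaging $\E[\partial_e(s_1\Phi)]=0$ over $e$ gives $\E[s_1'\Phi+\sum_js_1s_j'\Phi_j]=0$. Subtracting twice this identity yields (\ref{BH}), and Theorem \ref{th:BH} applies.
\end{proof}

\subsection{General lengths.}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $N$ and let $k$ be uniform on $[0,E]$. By rational independence, $e^{\ii k\ell}S$ converges in distribution to $U$ as $E\to\infty$. Let $U(t)=e^{\ii t\ell}U$, and let $\Pi$ be the configuration of the points $N\bar\ell t/2$ with $\det(1-U(t))=0$. All zeros of this determinant are real, so by Hurwitz's theorem $\Pi$ is a continuous function of the phases. The inner limit in the theorem is therefore $\E F(\Pi)$. It remains to compare $\Pi$ with the process of Theorem \ref{th:phases}, which is obtained by replacing $\ell$ with $\bar\ell$.

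Choose eigenphases $\vartheta_j(t)$ and orthonormal eigenvectors $u_j(t)$ of $U(t)$, analytic in $t$, with $\vartheta_j(0)\in(-\pi,\pi]$. The velocities $\vartheta_j'=\langle u_j,\ell u_j\rangle$ lie between two positive constants. Let $t_j$ be the zero of $\vartheta_j$, and let $t_j^0=-\vartheta_j(0)/\bar\ell$. For large $N$, the points of the two processes in a fixed window are of the form $N\bar\ell t_j/2$ and $N\bar\ell t_j^0/2$.

Put $f=\ell-\bar\ell$. Summing over the $j$ for which either point is in the window, we get
\[
\sum_j|t_j-t_j^0|\le C\int_{|t|\le C/N}\sum_j{\bf1}_{|\vartheta_j(t)|\le C/N}\,|\langle u_j(t),fu_j(t)\rangle|\,{\rm d}t .
\]
In the scalar product we may replace $f$ by $f_r=r^{-1}\sum_{n<r}U(t)^nfU(t)^{-n}$. The integrand is then at most $\Tr({\bf1}_I(U(t))|f_r|)$, where $I$ is an arc of length $C/N$.

The matrix $U(t)$ has the law of $U$. This law is invariant under multiplication by a scalar phase, which does not change $f_r$. So the expected integrand is at most $CN^{-1}\E\Tr|f_r|\le C(N^{-1}\E\Tr f_r^2)^{1/2}$. By (\ref{Bt}) and (A3), viewing $f$ as a vector with zero sum,
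\[
\Tr f_r^2=r^{-2}\sum_{n,n'<r}\langle f,B^{|n-n'|}f\rangle\le CN/r .
\]
Hence $\E\sum_jN|t_j-t_j^0|\le Cr^{-1/2}\to0$, and the two processes have the same limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gaps}]
Let $u\ge0$ be continuous and compactly supported, with $\int u=\pi$. For an ordered configuration $(x_j)$, put $F=\sum_ju(x_j)O(x_{j+1}-x_j)$. This function is vaguely continuous, and for fixed $N$ it is bounded on the configurations $\Pi_{N,k}$. The spectrum has density $N\bar\ell/2\pi$, so the inner limit in the corollary equals $\E F(\Pi)$.

The process $\Pi$ is stationary with intensity $1/\pi$, as is its limit. The nonnegative variables $\sum_ju(x_j)$ thus converge both in distribution and in expectation, so they are uniformly integrable. They dominate $|F|/\|O\|_\infty$. Therefore $\E F(\Pi)\to\E F({\rm Sine}_\beta)=\int O\,{\rm d}p_\beta$.
\end{proof}

\appendix
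\section{Circular ensembles}\label{app}

\begin{lemma}\label{lem:A1}
Let $z=1-L/N$ and $m\lesssim1$. Then $\|\wt\Theta_m\|\lesssim\psi$ with overwhelming probability.
\end{lemma}
\begin{proof}
For the CUE, the number of eigenvalues in an arc is a sum of independent Bernoulli variables with total variance at most $C\log N$ \cite{MM}. So its deviation $X$ from the mean satisfies $\E e^{|X|}\le N^C$.

The same bound holds for the COE. Indeed, keeping every second point in the union of two independent COE spectra gives a CUE spectrum \cite{Gun}, and $\E e^{|X|}\le\E e^{|X+X'|}$ for an independent copy $X'$.

Hence, with overwhelming probability, all these deviations are $O(1)$. Let $\wt R=(1-z\wt U)^{-1}$. An integration by parts gives $N^{-1}\Tr\wt R=1+O(L^{-1})$, and then (\ref{ward}) gives $\|\wt R\|_\HS^2\lesssim N^2/L$.

The eigenvectors of $\wt U$ are Haar distributed, in the orthogonal or the unitary group, and independent of the eigenvalues. By concentration of Gaussian quadratic forms and polarization, $\wt R_{ab}-\delta_{ab}\lesssim L^{-1/2}$ with overwhelming probability. The upper left $m\times m$ block of $\wt R$ is $(1-\wt\Theta_m)^{-1}$, and the result follows.
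\end{proof}

\begin{lemma}\label{lem:A2}
Fix a junction with $m\le m'\le N$. There is a unitary $m'\times m'$ matrix $O$, whose first $m$ columns are $\To^*$, with the following property: $\Xi(\wt\Theta_{m'})$ has the law of $O$ times the upper left $m'\times m$ block of $\wt\Gamma_m$. In particular, $\To\Xi(\wt\Theta_{m'})$ has the law of $\wt\Theta_m$.
\end{lemma}
\begin{proof}
By unitarity, $\Ti$ and $\To^*$ are isometries, and $M$ is a partial isometry from $({\rm Ran}\,\To^*)^\perp$ onto $({\rm Ran}\,\Ti)^\perp$. Complete $\To^*$ to a unitary matrix $O=(\To^*,O_2)$. Then $O'=(\Ti,MO_2)$ is unitary. If $\beta=1$, Takagi's factorization of the symmetric matrix $M$ lets us choose $O_2$ with $MO_2=\bar O_2$, and then $O'=\bar O$.

Let $\iota$ be the inclusion of $\C^m$ in $\C^{m'}$, and let $P=1-\iota\iota^*$. Then $M=O'PO^*$ and $\Ti=O'\iota$, so
\[
\Xi(\wt\Theta_{m'})=O\,\Theta(1-P\Theta)^{-1}\iota,\qquad\Theta=O^*\wt\Theta_{m'}O' .
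\]
The matrix $\Theta$ is obtained from $\wt\Theta_{m'}$ by replacing $\wt U$ with $(O^*\oplus1)\wt U(O'\oplus1)$, which has the same law. Finally, the resolvent identity shows that $\wt\Theta_{m'}(1-P\wt\Theta_{m'})^{-1}\iota$ is the upper left $m'\times m$ block of $\wt\Gamma_m$.
\end{proof}

\end{document}
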